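\documentclass{amsart}
\usepackage{amsmath, amssymb, enumerate}
\newtheorem{dfs}{Definition}[section]
\newtheorem{lms}[dfs]{Lemma}
\newtheorem{thms}[dfs]{Theorem}
\newtheorem{props}[dfs]{Proposition}
\newtheorem{conj}[dfs]{Conjecture}
\newtheorem{qus}[dfs]{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\ma}{\mathrm{M}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\dt}{d_{\tau}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hocolim}{hocolim}

\title{Not all ranks occur}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a simple, separable, unital, and approximately subhomogeneous
C$^*$-algebra of infinite dimension whose only continuous rank functions are
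the integer constants. This disproves a conjecture of Perera and Toms and
answers the rank problem negatively. The failure is as large as possible, since
the integer constants are ranks in every unital algebra. We also construct a
unital C$^*$-algebra, all of whose primitive quotients are the CAR algebra, in
which every full positive element has rank at least one at some trace. Thus,
without simplicity, the conjecture fails even approximately, and the Global
Glimm Problem has a negative answer.
\end{abstract}

\maketitle

\section{Introduction}

Computing the Cuntz semigroup $W(A)$ of a unital C$^*$-algebra $A$ involves two
tasks. Each positive element $b\in A\otimes\K$ has a \emph{rank function}
\[
\tau\mapsto \dt(b)=\lim_{n\to\infty}\tau(b^{1/n})
\]
on the simplex $\T(A)$ of tracial states. One must decide whether these
functions govern comparison, and one must decide which functions arise.

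For $A$ simple, exact, finite, and $\mathcal{Z}$-stable, Perera and Toms
(\cite{PT}) obtained an order embedding
\[
W(A)\longrightarrow V(A)\sqcup \mathrm{LAff}_b(\T(A))^{++}.
\]
Here $V(A)$ is the Murray--von Neumann semigroup, and the second summand
consists of the strictly positive, bounded, lower semicontinuous affine
functions. The embedding is an isomorphism precisely when the map $\iota$,
which sends a class containing no projection to its rank function, is onto.
They proved this for algebras of real rank zero and for algebras with finitely
many extreme traces. They also predicted that no regularity hypothesis is
needed (\cite[Section 8 and Question 9.2]{PT}):

\begin{conj}[Perera--Toms]\label{conj}
If $A$ is unital, stably finite, and without nonzero finite-dimensional
representations, then $\iota$ is onto. In particular, every element of
$\mathrm{LAff}_b(\T(A))^{++}$ is a rank function.
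\end{conj}

\noindent
The simple case, with elements of $A\otimes\K$ allowed, is now called the
\emph{rank problem} and is often attributed to N.~Brown. It is Problem XXIII of
\cite{STW}, and is recorded as open in \cite{EH}.

There has been much positive evidence. Brown, Perera, and Toms settled the
$\mathcal{Z}$-stable case (\cite{BPT}). Dadarlat and Toms treated algebras with
strict comparison and suitable trace simplices (\cite{DT}). For separable
algebras of stable rank one, all ranks occur by a theorem of Thiel in the
simple case (\cite{Th1}), and of Antoine, Perera, Robert, and Thiel in general
(\cite{APRT}). The latest advance is again due to Thiel (\cite{Th2}): in
\emph{every} simple, unital, infinite-dimensional C$^*$-algebra, each strictly
positive continuous affine function on $\T(A)$ is a uniform limit of rank
functions. Our main result shows that one cannot pass to the limit.

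\begin{thms}\label{main}
There is a simple, separable, unital, infinite-dimensional, and approximately
subhomogeneous C$^*$-algebra $A$ with the following property: if the rank
function of $b\in(A\otimes\K)_+$ is finite and continuous on $\T(A)$, then it
is a constant integer.
\end{thms}

\noindent
This algebra is nuclear and stably finite, yet not even the constant $1/2$ is a
rank. The conclusion is optimal, because the unit of $\ma_k(A)$ has rank $k$.
The rank problem has a negative answer for AH algebras, too.

\begin{thms}\label{ah}
There is a simple, separable, and unital AH algebra with more than one tracial
state in which every finite continuous rank function is constant.
\end{thms}

Conjecture \ref{conj} does not assume simplicity, and one might hope to save an
approximate version of it. Thiel proves such a version for algebras with the
Global Glimm Property (\cite{Th2}). The \emph{Global Glimm Problem}
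(\cite{ER}, \cite{TV}) asks whether this property holds for every C$^*$-algebra
without nonzero elementary ideal-quotients. In a unital algebra the property
provides two orthogonal full positive elements.

\begin{thms}\label{glimm}
There is a separable, unital, nuclear, and stably finite C$^*$-algebra $B$ such
that:
\begin{enumerate}[{\rm (i)}]
\item every irreducible representation of $B$ has image isomorphic to
$\ma_{2^\infty}$;
\item if $b\in(B\otimes\K)_+$ and $\dt(b)>0$ for all $\tau\in\T(B)$, then
$\dt(b)\geq1$ for some $\tau\in\T(B)$.
\end{enumerate}
In particular, $B$ does not contain two orthogonal full positive elements, and
the Global Glimm Problem has a negative answer.
\end{thms}

The idea behind Theorem \ref{main} is the following. A continuous rank function
yields, at late stages of an inductive system, families of positive
contractions with very few eigenvalues in $(0,1)$. Our connecting maps are
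dominated by tensoring with a bundle $F$ which comes from an irreducible
representation of a finite $2$-group. Up to $2$-completion, such a family has
an $F$-isotypic part. This part must consist of projections when fewer than
$\rank F$ eigenvalues lie in $(0,1)$, and so its rank cannot change along a
path.

Several ingredients are borrowed. Preserving a topological obstruction while
adding a small proportion of point evaluations is Villadsen's method
(\cite{V1}, \cite{V2}). Robert and R{\o}rdam applied it to divisibility
(\cite{RR}), and Toms recently combined it with degeneracy loci to obstruct
uniform property $\Gamma$ (\cite{To}). Joining representations of coprime
dimensions in order to exclude projections is an idea of Jiang and Su
(\cite{JS}). The isotypic decomposition rests on theorems of Dwyer--Zabrodsky
and Broto--Levi--Oliver, which descend from the Sullivan conjecture and are
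stated in Section 3. The characteristic class used for Theorem \ref{glimm} is
the one familiar from hyperplane mass partitions (\cite{Ra}, \cite{MVZ}).

Section 2 moves a continuous rank function to a finite stage. Sections 3 and 4
contain the topology. The simple algebra is built in Section 5, and Theorems
\ref{main} and \ref{ah} are proved in Section 6. Section 7 proves Theorem
\ref{glimm}, independently of Sections 3--6. Section 8 records what is left
open.

\section{Rank functions and comparison}

Tracial states are extended to $A\otimes\K$ using the unnormalised trace $\Tr$
on $\K$. We write $a\precsim b$ if $x_nbx_n^*\to a$ for some sequence $(x_n)$.
Rank functions are lower semicontinuous and respect $\precsim$. By
\cite[Proposition 2.2]{Ro}, positive elements satisfy
\begin{equation}\label{pert}
\|a-b\|<\delta,\ t\geq0\quad\Longrightarrow\quad
(a-t-\delta)_+\precsim(b-t)_+ .
\end{equation}
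A projection $Q\precsim b$ is Murray--von Neumann equivalent to a projection in
the hereditary subalgebra generated by $b$ (see the proof of
\cite[Proposition 2.2]{PT}).

\begin{lms}\label{stage}
Let $A$ be the closure of an increasing union of C$^*$-algebras $A_n$ with a
common unit, and assume $\T(A)\neq\emptyset$. Let $b\in(A\otimes\K)_+$ have a
finite continuous rank function $f$, and let $\epsilon>0$. Then there are
$j,n_0$ and a positive contraction $c\in\ma_j(A_{n_0})$ such that
\[
f(\tau)-\epsilon<\tau(c)\leq f(\tau),\quad\text{for all }\tau\in\T(A),
\]
and such that the following holds. For each $\eta>0$ and all large enough $m$,
there are positive contractions $e,e^-\in\ma_\infty(A_m)$ satisfying
\begin{enumerate}[{\rm (i)}]
\item $ee^-=e^-$, and $c\precsim e^-$ in $\ma_\infty(A_m)$;
\item $d_\sigma(e)<\sigma(c)+\epsilon$ and $d_\sigma(e-e^2)<\eta$, for all
$\sigma\in\T(A_m)$.
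\end{enumerate}
\end{lms}

\begin{proof}
Let $g_t$ be the continuous function which is $0$ on $[0,t]$, is $1$ on
$[2t,\infty)$, and is linear in between. As $t\downarrow0$, the lower
semicontinuous functions $\dt((b-t)_+)$ increase to the continuous function
$f$. The convergence is uniform by Dini's theorem.

Choose $\delta>0$ with $\dt((b-7\delta)_+)>f(\tau)-\epsilon$ for all $\tau$.
Choose $b_1\in\ma_j(A_{n_0})_+$ with $\|b-b_1\|<\delta$, and put
$c=g_{3\delta}(b_1)$. By \eqref{pert},
\[
\dt((b-7\delta)_+)\leq\dt((b_1-6\delta)_+)\leq\tau(c)
\leq\dt((b_1-3\delta)_+)\leq f(\tau).
\]

Given $\eta$, choose $0<\gamma<\delta/4$ with
$\dt((b-9\gamma)_+)>f(\tau)-\eta$ for all $\tau$. Choose $m\geq n_0$ and
$b_2\in\ma_\infty(A_m)_+$ with $\|b-b_2\|<\gamma$. Put
\[
e^+=g_\gamma(b_2),\qquad e=g_{2\gamma}(b_2),\qquad e^-=g_{4\gamma}(b_2).
\]
Then $ee^-=e^-$. Since $\|b_1-b_2\|<2\delta$, we have
$c\precsim(b_2-\delta)_+\precsim e^-$ in $\ma_\infty(A_m)$. This is (i).

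As above, \eqref{pert} gives $\tau(e^+)\leq f(\tau)$ and
$\tau(e^-)>f(\tau)-\eta$. Hence
\[
\tau(e^+-c)<\epsilon\quad\text{and}\quad\tau(e^+-e^-)<\eta,
\quad\text{for all }\tau\in\T(A).
\]
The same inequalities hold on $\T(A_m)$ for all large $m$. Otherwise, extend
the offending traces to states of $A$; a cluster point would be a trace on $A$
violating one of them. Now (ii) follows from $d_\sigma(e)\leq\sigma(e^+)$ and
$d_\sigma(e-e^2)\leq\sigma(e^+-e^-)$.
\end{proof}

\section{Spaces of approximate projections}

Let $\U$ be a complex inner product space of countably infinite dimension, such
as $\C^\infty=\bigcup_n\C^n$. An \emph{operator} on $\U$ will mean an operator
on a finite-dimensional subspace, extended by zero. For real $r,R>0$ and an
integer $0\leq S<R$, let $\Gr(S;\U)$ be the Grassmannian of $S$-dimensional
subspaces, and put
\begin{align*}
\mathcal{P}(r,R;\U)&=\{a\mid 0\leq a\leq1,\ \rank(a-a^2)<r,\ \rank a<R\},\\
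\mathcal{Q}(r,R,S;\U)&=\{(V,a)\in\Gr(S;\U)\times\mathcal{P}(r,R;\U)\mid
a|_V=\mathrm{id}_V\}.
\end{align*}
These spaces carry the direct limit topology over the finite-dimensional
subspaces of $\U$. They are functorial for linear isometries.

\begin{lms}\label{flags}
Each of these spaces is, naturally in $\U$, the homotopy colimit over a finite
poset of spaces of flags in $\U$ with prescribed dimensions. If a finite group
acts unitarily on $\U$, then the fixed point space is the homotopy colimit of
the corresponding spaces of invariant flags.
\end{lms}

\begin{proof}
By the spectral theorem, a positive contraction has a unique expression
$a=\sum_{i=0}^ut_iP_{V_i}$, where $t_i>0$, $\sum t_i=1$, and the $P_{V_i}$ are
the projections onto a flag $V_0\subsetneq\dots\subsetneq V_u$. We allow
$V_0=0$. Then $V_0=\ker(1-a)$, $\rank a=\dim V_u$, and
$\rank(a-a^2)=\dim V_u-\dim V_0$.

Consider the finite simplicial complex whose simplices are the nonempty sets
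$\sigma$ of integers in $[0,R)$ with $\max\sigma-\min\sigma<r$. Let
$\Fl_\sigma(\U)$ be the space of flags whose set of dimensions is $\sigma$.
Forgetting subspaces makes these into a diagram over the poset of simplices,
ordered by reverse inclusion. Its homotopy colimit is obtained from
$\coprod_\sigma|\sigma|\times\Fl_\sigma(\U)$ by gluing along faces. The formula
for $a$ is a continuous bijection from this space onto $\mathcal{P}(r,R;\U)$.
It is a homeomorphism, by compactness over each finite-dimensional subspace.

For $\mathcal{Q}$, use the integers in $[S,R)$ and flags
$V\subseteq V_0\subsetneq\dots\subsetneq V_u$. For $\Gr$, use a one-point poset.
Finally, an operator is invariant if and only if its flag is.
\end{proof}

We write $W^\wedge$ for the Bousfield--Kan $\mathbb{F}_2$-completion of $W$.
Spaces are replaced by their singular complexes when completions or mapping
spaces are formed. Call $W$ \emph{complete} if the natural map $W\to W^\wedge$
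is an equivalence, and \emph{of finite type} if each $H_i(W;\mathbb{F}_2)$ is
finite. We use the following standard facts from
\cite[Chapters I, VI, and IX]{BK}.

\begin{enumerate}
\item[(C1)] Completion preserves $\pi_0$ and, up to equivalence, disjoint
unions. It turns mod $2$ homology equivalences into equivalences. If $W$ is
simply connected, then $W\to W^\wedge$ is a mod $2$ homology equivalence and
$W^\wedge$ is complete.
\item[(C2)] There is a natural map $X\times W^\wedge\to(X\times W)^\wedge$.
Thus a map $\alpha\colon X\times W\to Z$ naturally induces a map
$\alpha^\sharp\colon W^\wedge\to\Map(X,Z^\wedge)$, which extends the adjoint of
$\alpha$.
\item[(C3)] $W^\wedge$ is the limit of a natural tower of fibrations
$(R_DW)_{D\geq0}$. If $W$ is of finite type, then each $R_DW$ has finitely many
components and finite homotopy groups.
\end{enumerate}

\noindent
(For the last assertion, recall that $R_DW$ is a finite homotopy limit of
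simplicial $\mathbb{F}_2$-vector spaces, each with finite homotopy groups.) If
$W$ is of finite type and a CW complex $X$ is an increasing union of finite
subcomplexes $X_D$, then it follows that
\begin{equation}\label{lim}
[X,W^\wedge]=\varprojlim_D\,[X_D,R_DW],
\quad\text{an inverse limit of finite sets.}
\end{equation}
Indeed, $\Map(X,W^\wedge)$ is the limit of the tower of fibrations
$\Map(X_D,R_DW)$. Its terms have finite $\pi_0$ and $\pi_1$, so the $\lim^1$
term of the Milnor sequence vanishes.

We shall also need two deeper results. The first is due to Dwyer and Zabrodsky
(\cite{DZ}); for the completed form see \cite[Theorem 3.2]{JMO} and \cite{BN}.

\begin{thms}\label{dz}
Let $P$ be a finite $2$-group and $K$ a compact connected Lie group. For a
homomorphism $\rho\colon P\to K$, let $C_K(\rho)$ be the centraliser of its
image. The homomorphisms $P\times C_K(\rho)\to K$ induce an equivalence
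\[
\coprod_{\rho}\B C_K(\rho)^\wedge\longrightarrow\Map(\B P,\B K^\wedge),
\]
where $\rho$ runs over conjugacy classes of homomorphisms.
\end{thms}

The second is \cite[Proposition 4.2]{BLO}. It is proved there for finite
categories whose higher limits vanish above a fixed degree, and these include
finite posets.

\begin{thms}\label{blo}
Let $P$ be a finite $2$-group and $(L_\sigma)$ a diagram of spaces over a finite
poset. Suppose that $\Map(\B P_0,L_\sigma)$ is complete and of finite type for
every $\sigma$ and every subgroup $P_0\leq P$, the trivial one included. Then
the natural map
\[
\bigl(\hocolim_\sigma\Map(\B P,L_\sigma)\bigr)^\wedge\longrightarrow
\Map\bigl(\B P,(\hocolim_\sigma L_\sigma)^\wedge\bigr)
\]
is an equivalence.
\end{thms}

Fix a finite $2$-group $P$ and a CW model of $\B P$ with finite skeleta
$\B P^{(D)}$. Put $\U_P=\bigoplus_F\C^\infty\otimes F$, where $F$ runs over the
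irreducible unitary representations of $P$. The bundle
$\mathrm{E}P\times_P\U_P$ is a countable direct sum of bundles of finite rank,
so we may embed it isometrically in $\B P\times\C^\infty$.

Let $Z(\U)$ denote one of the spaces $\mathcal{P}$, $\mathcal{Q}$, $\Gr$, with
fixed parameters, formed over $\U\otimes\C^d$ for a fixed $d\geq1$. The
embedding gives a map
\[
\alpha\colon\B P\times Z(\U_P)^P\longrightarrow Z(\C^\infty),
\]
which commutes with natural transformations between such functors $Z$.

\begin{props}\label{fixed}
The space $Z(\C^\infty)$ is of finite type, and
\[
\alpha^\sharp\colon\bigl(Z(\U_P)^P\bigr)^\wedge\longrightarrow
\Map\bigl(\B P,Z(\C^\infty)^\wedge\bigr)
\]
is an equivalence.
\end{props}

\begin{proof}
Write $Z=\hocolim_\sigma\Fl_\sigma$ as in Lemma \ref{flags}, suppressing the
factor $\C^d$. The space $\Fl_\sigma(\C^\infty)$ is the quotient of a
contractible space of isometries $\C^n\to\C^\infty$ by a block diagonal product
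$K$ of unitary groups. It is therefore a model of $\B K$. It is of finite type,
and hence so is the finite homotopy colimit $Z(\C^\infty)$.

An invariant flag in $\U_P$ determines a conjugacy class of homomorphisms
$\rho\colon P\to K$. The flags of class $\rho$ form the quotient by $C_K(\rho)$
of the space of equivariant isometries $(\C^n,\rho)\to\U_P$. The latter space
is a product of infinite Stiefel manifolds, and so is contractible. Thus
\[
\Fl_\sigma(\U_P)^P\simeq\coprod_\rho\B C_K(\rho).
\]
On the summand indexed by $\rho$, the map $\alpha$ classifies the $K$-bundle
associated with $P\times C_K(\rho)\to K$.

There are finitely many classes $\rho$, and each $C_K(\rho)$ is a product of
unitary groups. Put $L_\sigma=\Fl_\sigma(\C^\infty)^\wedge$. By Theorem
\ref{dz} and (C1),
\[
\Fl_\sigma(\U_P)^P\longrightarrow\Map(\B P,L_\sigma)
\]
is a mod $2$ homology equivalence, and its target is complete and of finite
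type. The same applies to subgroups of $P$, so Theorem \ref{blo} is available.
The maps
\[
Z(\U_P)^P\to\hocolim_\sigma\Map(\B P,L_\sigma),\qquad
Z(\C^\infty)\to\hocolim_\sigma L_\sigma
\]
are mod $2$ homology equivalences, and they intertwine $\alpha$ with
evaluation. By (C1) and (C2), they identify $\alpha^\sharp$ with the
equivalence of Theorem \ref{blo}.
\end{proof}

\section{An obstruction theorem}

Along a path of projections from $a_0\otimes1_q$ to $a_1\otimes1_p$, the rank
is constant and is a common multiple of $p$ and $q$. In this section we extend
this observation to certain families of approximate projections.

\begin{dfs}
A \emph{gap} is a quintuple $(p,q,s,\ell,k)$ of positive integers such that
$ps<k$, $q\ell\leq k$, and no common multiple $M$ of $p$ and $q$ satisfies
$ps\leq M<q\ell$. We call $k$ the \emph{size} of the gap.
\end{dfs}

\noindent
There are finitely many gaps of each size. Given a gap and an integer
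$\nu\geq1$, put
\begin{align*}
Z_0^\nu(\U)&=\mathcal{P}(\nu/q,\ \nu\ell;\ \U\otimes\C^p),&
Z_1^\nu(\U)&=\mathcal{Q}(\nu/p,\ \nu k/p,\ \nu s;\ \U\otimes\C^q),\\
Z_2^\nu(\U)&=\mathcal{P}(\nu,\ \nu k;\ \U\otimes\C^p\otimes\C^q),&
Z_3^\nu(\U)&=\Gr(\nu s;\ \U\otimes\C^q).
\end{align*}
We omit $\U$ when it is $\C^\infty$. There are natural maps
\begin{equation}\label{zig}
Z_0^\nu\longrightarrow Z_2^\nu\longleftarrow Z_1^\nu\longrightarrow Z_3^\nu,
\end{equation}
given by $a\mapsto a\otimes1_q$, by $(V,a)\mapsto a\otimes1_p$ with the tensor
factors reordered, and by $(V,a)\mapsto V$.

\begin{dfs}
Let $\xi$ be a complex vector bundle of rank $\nu$ over a CW complex $X$. We say
that $\xi$ \emph{crosses} the gap if there are homotopy classes
$u\in[X,(Z_0^\nu)^\wedge]$ and $v\in[X,(Z_1^\nu)^\wedge]$ such that
\begin{enumerate}[{\rm (i)}]
\item $u$ and $v$ have the same image in $[X,(Z_2^\nu)^\wedge]$;
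\item the image of $v$ in $[X,(Z_3^\nu)^\wedge]$ is the class induced by a
classifying map $X\to Z_3^\nu$ of $\xi^{\oplus s}$.
\end{enumerate}
\end{dfs}

\noindent
Maps into the uncompleted spaces which satisfy the analogous conditions give a
crossing. Crossings restrict to subcomplexes. We use the same letter for a
representation of $P$ and for the associated bundle over $\B P$, and we write
$\boxtimes$ for the external tensor product.

\begin{thms}\label{obstruction}
Fix a gap.
\begin{enumerate}[{\rm (i)}]
\item The line bundle over a point does not cross it.
\item Suppose that a bundle $\xi$ over a finite CW complex $X$ does not cross
it. Let $F$ be an irreducible representation of a finite $2$-group $P$. Then,
for all large enough $D$, the bundle $\xi\boxtimes F$ over $X\times\B P^{(D)}$
does not cross it.
\end{enumerate}
\end{thms}

\begin{proof}
(i) When $\nu=1$, all the operators in \eqref{zig} are projections. Completion
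preserves $\pi_0$, so a crossing gives projections $a_0,a_1$ with
$\rank a_0<\ell$, $\rank a_1\geq s$, and $q\rank a_0=p\rank a_1$. The
definition of a gap forbids this.

(ii) Put $\nu=\rank\xi$ and $\mu=\dim F$. We first show that $\xi\boxtimes F$
does not cross the gap over the whole of $X\times\B P$.

Let $W_i=Z_i^{\mu\nu}(\U_P)^P$. By Schur's lemma, an invariant operator has the
form $a=\bigoplus_{F'}a_{F'}\otimes1_{F'}$, summed over the irreducible
representations of $P$. Therefore
\begin{equation}\label{iso}
\mu\rank a_F\leq\rank a,\qquad\mu\rank(a_F-a_F^2)\leq\rank(a-a^2).
\end{equation}
Let $W_3'\subseteq W_3$ be the component consisting of subspaces of the form
$V_F\otimes F$, and let $W_1'\subseteq W_1$ be its preimage. By \eqref{iso}, the
rules $a\mapsto a_F$ and $V_F\otimes F\mapsto V_F$ define a map $\beta$ from the
diagram
\[
W_0\longrightarrow W_2\longleftarrow W_1'\longrightarrow W_3'
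\]
to the diagram \eqref{zig}.

Suppose that we have a crossing over $X\times\B P$. Proposition \ref{fixed}
gives bijections
\[
[X,W_i^\wedge]\cong[X\times\B P,(Z_i^{\mu\nu})^\wedge],\qquad 0\leq i\leq 3,
\]
compatible with the maps of the diagrams. So we obtain $u\in[X,W_0^\wedge]$ and
$v\in[X,W_1^\wedge]$ with the same image in $[X,W_2^\wedge]$.

Let $\chi\colon X\to Z_3^\nu$ classify $\xi^{\oplus s}$, and define
$\chi'\colon X\to W_3'$ by $\chi'(x)=\chi(x)\otimes F$. The map
$(x,y)\mapsto\alpha(y,\chi'(x))$ classifies $(\xi\boxtimes F)^{\oplus s}$.
Hence the image of $v$ in $[X,W_3^\wedge]$ is the class of $\chi'$. By (C1), $v$
takes values in $(W_1')^\wedge$. Applying $\beta^\wedge$ to $u$ and $v$ now shows
that $\xi$ crosses the gap, contrary to hypothesis.

It remains to pass to a skeleton. Suppose that there are crossings over
$X_D=X\times\B P^{(D)}$ for arbitrarily large $D$, and hence for all $D$. Let
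$\mathcal{S}_D$ be the set of pairs in
\[
[X_D,R_DZ_0^{\mu\nu}]\times[X_D,R_DZ_1^{\mu\nu}]
\]
which satisfy the two conditions for a crossing, with $R_D$ in place of
completion. These sets are finite and nonempty, so their inverse limit is
nonempty. By \eqref{lim}, applied to all four spaces, an element of the limit
is a crossing over $X\times\B P$. We have just shown that there is none.
\end{proof}

\section{A simple inductive limit}

In this section and the next, representations are unital and
finite-dimensional. Two representations $C\to\ma_N$ are \emph{homotopic} if
they are joined by a pointwise continuous path of representations. Unitarily
equivalent representations are homotopic. For a Hermitian bundle $H$, we write
$\End(H)$ for the C$^*$-algebra of its continuous endomorphisms.

\begin{dfs}
A separable unital C$^*$-algebra $C$ is \emph{admissible} if
\begin{enumerate}[{\rm (a)}]
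\item it is subhomogeneous;
\item any two of its representations of the same dimension are homotopic;
\item it has two representations of coprime positive dimensions.
\end{enumerate}
\end{dfs}

\begin{lms}\label{block}
Let $C$ be admissible, let $\rho\colon C\to\ma_r$ be a representation, and let
$F$ be a nonzero Hermitian bundle over a connected finite CW complex $Y$. Then
there are an admissible algebra $C'$ and unital $*$-homomorphisms
\[
C\stackrel{\phi}{\longrightarrow}C'\stackrel{\lambda}{\longrightarrow}
C\otimes\End(F\oplus\C^r),
\]
with $\lambda$ surjective, such that
\begin{enumerate}[{\rm (i)}]
\item $\lambda\phi(a)=(a\otimes1_F)\oplus(1\otimes\rho(a))$ for all $a\in C$;
\item $\pi\phi$ contains $\rho$ for each irreducible representation $\pi$ of
$C'$.
\end{enumerate}
\end{lms}

\begin{proof}
Put $C_1=C\otimes\End(F\oplus\C^r)$. By (c), every large integer is the
dimension of a representation of $C$. So there is a representation
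$\omega\colon C\to\ma_w$ containing $\rho$, with $w$ coprime to the dimension
of some irreducible representation of $C_1$. Put $C_2=C_1\oplus\ma_w$. Define
$\psi\colon C\to C_2$ by the formula in (i) on the first summand, and by
$\omega$ on the second.

The irreducible representations of $C_2$ are the projection onto $\ma_w$ and
the maps $\pi\otimes\mathrm{ev}_y$, with $\pi$ irreducible and $y\in Y$. The
composition of any of them with $\psi$ contains $\rho$. By (b) and the
connectedness of $Y$, the homotopy class of $\pi\otimes\mathrm{ev}_y$ depends
only on $\dim\pi$. Hence, by (a), the commutative monoid of homotopy classes of
representations of $C_2$ is finitely generated.

By R\'edei's theorem (\cite{Re}), every congruence on a finitely generated
commutative monoid is finitely generated. Choose pairs
$\pi_i,\pi_i'\colon C_2\to\ma_{k_i}$, $1\leq i\leq l$, which generate the
congruence of having equal dimension. Put
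\[
C'=\Bigl\{(x,g_1,\dots,g_l)\in C_2\oplus\bigoplus_i\mathrm{C}([0,1],\ma_{k_i})
\Bigm| g_i(0)=\pi_i(x),\ g_i(1)=\pi_i'(x)\Bigr\}.
\]
The map $C'\to C_2$ is onto, with kernel
$\bigoplus_i\mathrm{C}_0((0,1),\ma_{k_i})$. Let $\lambda$ be its composition
with the projection onto $C_1$.

The irreducible representations of $C'$ are those of $C_2$ and the evaluations
at interior points of the intervals. So $C'$ satisfies (a), and it satisfies
(c) by the choice of $w$. Sliding evaluations to endpoints shows that every
representation of $C'$ is homotopic to one which factors through $C_2$. Since
$\pi_i$ and $\pi_i'$ are homotopic as representations of $C'$, property (b)
follows.

Up to unitary equivalence, $\pi_i\psi=\rho\oplus\zeta_i$ and
$\pi_i'\psi=\rho\oplus\zeta_i'$. The representations $\zeta_i$ and $\zeta_i'$
are homotopic, by (b) for $C$. So there is a path $\gamma_i$ from $\pi_i\psi$
to $\pi_i'\psi$ through representations containing $\rho$. The map
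$\phi=(\psi,\gamma_1,\dots,\gamma_l)$ has the required properties.
\end{proof}

By (i), $\phi$ is injective, and we treat it as an inclusion. We now construct
admissible algebras $A_1\subseteq A_2\subseteq\cdots$, beginning with
$A_1=\mathrm{C}([0,1])$. Given $A_n$, make the following choices in order.

\begin{enumerate}
\item Choose $D_n$ which bounds the dimensions of the irreducible
representations of $A_n$, and of two representations as in (c).
\item Choose a dense sequence $(a_{n,l})_l$ in $A_n$, and a representation
$\rho_n\colon A_n\to\ma_{r_n}$ with $\|\rho_n(a_{i,l})\|=\|a_{i,l}\|$ for all
$i,l\leq n$.
\item Choose a finite $2$-group $P_n$ with an irreducible representation $F_n$
of dimension $\nu_n\geq2^nr_n$. A direct power of the dihedral group of order
$8$ will do.
\item Choose a connected finite skeleton $Y_n$ of $\B P_n$ so large that, for
each $i\leq n$, the bundle $F_i\boxtimes\dots\boxtimes F_n$ over
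$Y_i\times\dots\times Y_n$ crosses no gap of size at most $iD_i^2$.
\item Apply Lemma \ref{block} to $A_n$, $\rho_n$, and $F_n|_{Y_n}$. This gives
$A_{n+1}$ and a surjection
$\lambda_n\colon A_{n+1}\to A_n\otimes\End(F_n\oplus\C^{r_n})$.
\end{enumerate}

\noindent
Step (4) imposes finitely many conditions. Each holds for all large skeleta by
Theorem \ref{obstruction}(ii). The hypothesis of that theorem is supplied by
the previous stage if $i<n$, and by Theorem \ref{obstruction}(i) if $i=n$.

\begin{props}\label{simple}
The limit $A=\overline{\bigcup_nA_n}$ is simple, separable, unital,
infinite-dimensional, and approximately subhomogeneous.
\end{props}

\begin{proof}
A nonzero closed ideal of $A$ contains a nonzero element $a$ of some $A_i$. By
(2), $\rho_n(a)\neq0$ for some $n\geq i$. By Lemma \ref{block}(ii), no
irreducible representation of $A_{n+1}$ annihilates $a$. So $a$ is full in
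$A_{n+1}$, and the ideal contains the unit. Since $\lambda_n$ is onto,
$\dim A\geq\nu_n^2$ for all $n$. The other properties are clear.
\end{proof}

\section{Continuous ranks}

We keep the notation of Section 5, and put
$\kappa_n=\prod_{i\geq n}(1+2^{-i})$. Then $\kappa_n\to1$. For $n<m$, consider
the bundles
\[
\xi=F_n\boxtimes\dots\boxtimes F_{m-1}\ \subseteq\
H=(F_n\oplus\C^{r_n})\boxtimes\dots\boxtimes(F_{m-1}\oplus\C^{r_{m-1}})
\]
over $Y=Y_n\times\dots\times Y_{m-1}$. Their ranks $\nu=\rank\xi$ and
$h=\rank H$ satisfy $\nu\leq h\leq\kappa_n\nu$.

Composing the maps $\lambda_i$ gives a unital $*$-homomorphism
$\Lambda\colon A_m\to A_n\otimes\End(H)$. For a representation
$\pi\colon A_n\to\ma_N$ and $y\in Y$, put
\[
\pi_y=(\pi\otimes\mathrm{ev}_y)\circ\Lambda .
\]
This is a representation of $A_m$ on $\C^N\otimes H_y$, and it depends
continuously on $(\pi,y)$. By Lemma \ref{block}(i) and induction on $m$,
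\begin{equation}\label{dom}
\C^N\otimes\xi_y\text{ reduces }\pi_y|_{A_n},\text{ and }A_n
\text{ acts on it by }\pi\otimes1 .
\end{equation}

Let $b\in(A\otimes\K)_+$ have a finite continuous rank function $f$, and let
$0<\epsilon<1$. Take $c\in\ma_j(A_{n_0})$ from Lemma \ref{stage}. Fix
$n\geq\max\{n_0,j+3\}$ so large that
\begin{equation}\label{large}
j(\kappa_n-1)+\epsilon\kappa_n\leq2\epsilon .
\end{equation}
In particular $\kappa_n\leq2$. For a representation $\pi\colon A_n\to\ma_N$,
put $t(\pi)=\Tr\pi(c)/N$. This number lies in $[0,j]$.

\begin{props}\label{key}
Let $\pi^0$ and $\pi^1$ be representations of $A_n$ of dimensions $p$ and $q$,
both at most $D_n$. Then some common multiple $M\geq0$ of $p$ and $q$ satisfies
\[
t(\pi^1)\leq\frac{M}{pq}\leq t(\pi^0)+2\epsilon .
\]
\end{props}

\begin{proof}
Apply Lemma \ref{stage} with $\eta=1/(2D_n^2)$. We obtain $m>n$ and
$e,e^-\in\ma_{j'}(A_m)$, for some $j'\geq j$. Let $\xi,H,Y$ be as above.

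Let $\pi$ be any representation of $A_n$ of dimension $N\leq D_n^2$. By
\eqref{dom},
\[
\Tr\pi_y(c)\leq\nu Nt(\pi)+jN(h-\nu).
\]
Apply Lemma \ref{stage}(ii) to the normalised trace of $\pi_y$, and use
\eqref{large}. For every $y\in Y$ we find
\begin{align}
\rank\pi_y(e)&<\Tr\pi_y(c)+\epsilon Nh\leq\nu N(t(\pi)+2\epsilon),\label{r1}\\
\rank\pi_y(e-e^2)&<\eta Nh\leq\nu .\label{r2}
\end{align}

Put
\[
s=\rank\pi^1(c),\qquad\ell=\lfloor p(t(\pi^0)+2\epsilon)\rfloor+1,\qquad k=npq.
\]
Then $ps\leq jpq<k$, $q\ell\leq(j+3)pq\leq k$, and $k\leq nD_n^2$. It is enough
to find a common multiple $M$ of $p$ and $q$ with $ps\leq M<q\ell$. Indeed, $q$
divides $M$, so that
\[
t(\pi^1)\leq\frac{s}{q}\leq\frac{M}{pq}\leq\frac{\ell-1}{p}
\leq t(\pi^0)+2\epsilon .
\]
Suppose that there is no such $M$. Then $s\geq1$, and $(p,q,s,\ell,k)$ is a gap
of size at most $nD_n^2$. We show that $\xi$ crosses it, contradicting step (4)
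of the construction.

Embed $\C^{j'}\otimes H$ isometrically in $Y\times\C^\infty$, and put
$a_i(y)=\pi^i_y(e)$ for $i=0,1$. By property (b), there is a path $\pi^{(x)}$,
$x\in[0,1]$, of representations of $A_n$ on $\C^p\otimes\C^q$ from
$\pi^0\otimes1_q$ to $1_p\otimes\pi^1$. By \eqref{r1} and \eqref{r2}, the formula
$(x,y)\mapsto\pi^{(x)}_y(e)$ defines a homotopy in $Z_2^\nu$ from
$a_0\otimes1_q$ to $a_1\otimes1_p$. At the endpoints this gives
\[
\rank(a_0-a_0^2)<\nu/q,\qquad\rank(a_1-a_1^2)<\nu/p,\qquad\rank a_1<\nu k/p.
\]
Also $\rank a_0<\nu\ell$ by \eqref{r1}. Thus $a_0$ maps $Y$ into $Z_0^\nu$.

Let $Q$ be the projection onto the subbundle
$(\operatorname{range}\pi^1(c))\otimes\xi\cong\xi^{\oplus s}$. By \eqref{dom}
and Lemma \ref{stage}(i), we have
\[
Q\precsim(\pi^1_y(c))_{y\in Y}\precsim(\pi^1_y(e^-))_{y\in Y}
\]
in $\End(\C^{j'}\otimes\C^q\otimes H)$. So $Q$ is equivalent to a projection $Q'$
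in the hereditary subalgebra generated by the last element. Since $ee^-=e^-$,
we have $a_1Q'=Q'$. If $V$ is the range of $Q'$, then $(V,a_1)$ maps $Y$ into
$Z_1^\nu$, and $V\cong\xi^{\oplus s}$. The maps $a_0$ and $(V,a_1)$ give the
desired crossing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $A$ from Proposition \ref{simple}, and let $f,\epsilon,c,n$ be as above.
Since $A_n$ is subhomogeneous, its extreme tracial states are the normalised
traces of its irreducible representations. Proposition \ref{key} therefore
shows that the interval
\[
I=\{\sigma(c)\mid\sigma\in\T(A_n)\}
\]
has length at most $2\epsilon$. For each $\tau\in\T(A)$ we have $\tau(c)\in I$
and $\tau(c)\leq f(\tau)<\tau(c)+\epsilon$. So $f$ varies by at most
$3\epsilon$. As $\epsilon$ was arbitrary, $f$ is constant.

Now apply Proposition \ref{key} to two representations of coprime dimensions.
Then $z=M/pq$ is an integer with $\min I\leq z\leq\max I+2\epsilon$, and so
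$|f-z|\leq4\epsilon$. Letting $\epsilon\to0$, we conclude that $f$ is an
integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ah}]
Repeat the construction, ignoring condition (c). In step (5), take
$A_{n+1}=A_n\otimes\End(F_n\oplus\C^{r_n})$ and $\lambda_n=\mathrm{id}$, with the
inclusion given by the formula in Lemma \ref{block}(i). Each $A_n$ is then the
endomorphism algebra of a bundle over a connected finite complex. Conditions
(a) and (b) hold, as does Lemma \ref{block}(ii). The proofs of simplicity, of
Proposition \ref{key}, and of the constancy of $f$ did not use (c), and so they
still apply.

It remains to find two traces. Fix $y_i\in Y_i$ for all $i$. For $x\in\{0,1\}$,
let $\sigma_x^m$ be the normalised trace of $A_m$ at the point
$(x,y_1,\dots,y_{m-1})$. If $g\in A_1$ is the identity function on $[0,1]$, then
\[
\sigma_1^m(g)-\sigma_0^m(g)=\prod_{i<m}\frac{\nu_i}{\nu_i+r_i}
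\geq\frac{1}{\kappa_1}.
\]
Limits along a free ultrafilter give two distinct tracial states on the
inductive limit.
\end{proof}

\section{The Global Glimm Problem}

Let
\[
u=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
v=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad d_i=2^{i-1}.
\]
Let $E_i$ be the algebra of continuous functions
$g\colon S^{d_{2i-1}}\times S^{d_{2i}}\to\ma_2$ such that
\[
g(-x,y)=ug(x,y)u,\qquad g(x,-y)=vg(x,y)v .
\]
Put $B_n=E_1\otimes\dots\otimes E_n$ and $B=\bigotimes_{i\geq1}E_i$.

Fix $n\geq1$, and put $N=2^n$. Conjugation by $u$ commutes with conjugation by
$v$, so we have an action of $(\mathbb{Z}/2)^{2n}$ on
$\ma_N=\ma_2^{\otimes n}$. The algebra $B_n$ consists of the sections of the
associated $\ma_N$-bundle over the closed manifold
\[
X_n=\prod_{i=1}^{2n}\mathbb{R}\mathrm{P}^{d_i},\qquad\dim X_n=N^2-1.
\]

\begin{lms}\label{sw}
The real vector bundle over $X_n$ of traceless self-adjoint elements has nonzero
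top Stiefel--Whitney class.
\end{lms}

\begin{proof}
The tensor products of the matrices $1,u,v,iuv$ form a basis of joint
eigenvectors for the self-adjoint part of $\ma_N$. Each character of
$(\mathbb{Z}/2)^{2n}$ occurs exactly once, and the trivial character belongs to
the identity matrix. So our bundle is the sum of the $N^2-1$ line bundles given
by the nontrivial characters.

We have $H^*(X_n;\mathbb{F}_2)=\mathbb{F}_2[t_1,\dots,t_{2n}]/(t_i^{d_i+1})$. By
Moore's determinant identity, the top class is
\[
\prod_{0\neq\chi\in\mathbb{F}_2^{2n}}\ \sum_i\chi_it_i
=\det\bigl(t_i^{2^{l-1}}\bigr)_{i,l}
=\sum_{\omega\in S_{2n}}\prod_it_i^{d_{\omega(i)}} .
\]
A term vanishes unless $\omega(i)\leq i$ for every $i$, that is, unless $\omega$
is the identity. The class is thus $\prod_it_i^{d_i}\neq0$.
\end{proof}

The next proposition shows that this obstruction persists in all matrix
algebras over $B_n$.

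\begin{props}\label{mult}
Let $k\geq1$, and let $h\in\ma_k(B_n)$ be self-adjoint. Then, at some point of
$X_n$, the largest eigenvalue of $h$ has multiplicity at least $N$.
\end{props}

\begin{proof}
Let $\Sigma_l$ be the set of self-adjoint $kN\times kN$ matrices whose largest
eigenvalue has multiplicity exactly $l$. It is a submanifold of codimension
$l^2-1$. Indeed, near one of its points the spectral subspace of the $l$ largest
eigenvalues varies smoothly, and the traceless part of the restriction to that
subspace is a submersion with zero set $\Sigma_l$. The $\Sigma_l$ are invariant
under unitary conjugation. They therefore define submanifolds, denoted in the
same way, of the vector bundle whose sections are the self-adjoint elements of
$\ma_k(B_n)$. The union $\Sigma=\bigcup_{l\geq N}\Sigma_l$ is closed.

Suppose that $h$ misses $\Sigma$. After a small perturbation, $h$ is smooth.
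Choose a smooth traceless self-adjoint $g\in B_n$ with $\|g\|<1$, transverse to
the zero section. By Lemma \ref{sw}, $g$ has an odd number of zeros. The section
\[
h_0=\mathrm{diag}(1+g,0,\dots,0)
\]
meets $\Sigma$ exactly at these zeros. There it lies in $\Sigma_N$ and is
transverse to it.

Join $h_0$ to $h$ by a smooth section over $X_n\times[0,1]$. By the
transversality theorem we may arrange, without changing the ends, that it is
transverse to $\Sigma_l$ for every $l\geq N$. Since
\[
\dim(X_n\times[0,1])=N^2<(N+1)^2-1,
\]
it misses $\Sigma_l$ for $l>N$. The preimage of $\Sigma$ is therefore a compact
one-dimensional manifold whose boundary is the zero set of $g$. But such a
manifold has an even number of boundary points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{glimm}]
The algebra $B$ is a unital inductive limit of separable homogeneous algebras,
so it is separable, nuclear, and stably finite. The centre of each $E_i$ is
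central in $B$, and so acts by scalars in any irreducible representation of
$B$. The restriction of the representation to $E_i$ then factors through a fibre
$\ma_2$. This proves (i).

Let $b$ be as in (ii). By lower semicontinuity and the compactness of $\T(B)$,
there is $\delta>0$ with $\dt((b-2\delta)_+)>0$ for every $\tau$. Choose
$b'\in\ma_k(B_n)_+$ with $\|b-b'\|<\delta$, and put $c=(b'-\delta)_+$. By
\eqref{pert},
\[
(b-2\delta)_+\precsim c\precsim b .
\]
For $x\in X_n$, the normalised trace of $B_n$ at $x$ extends to a product trace
$\tau_x$ on $B$, and $d_{\tau_x}(c)=\rank c(x)/N$. Hence $c(x)\neq0$ for every
$x$. Proposition \ref{mult} gives a point $x$ with $\rank c(x)\geq N$, and there
$d_{\tau_x}(b)\geq1$. This proves (ii).

Full positive elements have strictly positive rank functions. If two of them in
$B$ were orthogonal, their rank functions would have sum at most $1$. Each would
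then be less than $1$ everywhere, contradicting (ii). So $B$ fails the Global
Glimm Property. On the other hand, a nonzero elementary ideal-quotient would
give an irreducible representation whose image contains the compact operators,
and (i) excludes this.
\end{proof}

\section{Concluding remarks}

The algebra $B$ is explicit. The simple algebras are not, because the skeleta
$Y_n$ come from a compactness argument and we have no bound on their dimensions.

By \cite{Th1} and \cite{Th2}, the algebras of Theorems \ref{main} and \ref{ah}
have neither stable rank one nor strict comparison. They show that these
hypotheses cannot simply be deleted from the known realisation theorems.
Likewise, Theorem \ref{glimm} shows that the Global Glimm Property in Thiel's
density theorem cannot be replaced by the absence of elementary
ideal-quotients.

All of our examples are nuclear, while the argument of \cite{Th2} uses the
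linearity of traces. We have not settled the following question.

\begin{qus}
Let $A$ be simple, separable, unital, infinite-dimensional, and stably finite,
with strict comparison by $2$-quasitraces. Is every strictly positive lower
semicontinuous affine function on $\mathrm{QT}(A)$ a rank function?
\end{qus}

\end{document}
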